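# Björner's partial unimodality conjecture and sharp ratios of face numbers of polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Björner's conjecture that the $f$-vector of every convex polytope increases on its first quarter and decreases on its last quarter. More generally, we determine the infimum of $f_k/f_j$ over all $d$-polytopes, for all $d,j,k$. The same bounds hold for shadows of arbitrary families of faces. It follows that all 6-polytopes have unimodal $f$-vectors. The proof transfers the hard Lefschetz theorem from the intersection cohomology sheaf of a fan to the ordinary cellular chain complex of that fan.

## 1. Introduction

Let $f_j(P)$ be the number of $j$-dimensional faces of a convex $d$-polytope $P$. The sequence $(f_0,\dots,f_{d-1})$ need not be unimodal [3]. Björner conjectured that part of unimodality survives (see [16, §2.1]).

**Conjecture (Björner).** For every convex polytope of dimension $d\ge3$,
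$$f_0<f_1<\dots<f_{\lceil (d-1)/4\rceil},\qquad f_{\lfloor 3(d-1)/4\rfloor}>\dots>f_{d-2}>f_{d-1}. \tag{1}$$

Throughout the paper $d\ge2$, and
$$a=\lfloor d/2\rfloor,\qquad b=\lceil d/2\rceil,\qquad r_j=\binom aj+\binom bj .$$

### Previous results

Björner [4] proved (1) for simplicial polytopes, and hence for simple ones, using the $g$-theorem.

For arbitrary polytopes, the strongest result of this kind that I know is due to Hinman [9]. Answering a question of Bárány, he proved
$$f_k\ge \tfrac12 r_k\,f_0,\qquad f_{d-1-k}\ge\tfrac12 r_k\,f_{d-1}. \tag{2}$$
He later showed that these constants are optimal [10], and extended the second inequality to shellable strongly regular CW spheres [11]. The inequalities (2) compare a face number with $f_0$ or $f_{d-1}$. They do not compare two intermediate face numbers.

For $d\le5$, the conjecture says only that $f_0<f_1$ and $f_{d-2}>f_{d-1}$, which is elementary. The first nontrivial instance is $f_1<f_2$ for $d=6$. Werner [14] showed that even $f_1\le f_2$ does not follow from the linear inequalities then known for flag vectors of 6-polytopes. To my knowledge, the conjecture has remained open for every $d\ge6$.

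### New results

For a set $\mathcal F$ of $j$-faces of $P$, let $\nabla_k\mathcal F$ be the set of $k$-faces that contain a member of $\mathcal F$.

**Theorem 1.** *Let $P$ be any convex $d$-polytope, let $0\le j<k\le\lceil d/2\rceil$, and let $\mathcal F$ be a nonempty set of $j$-faces of $P$. Then*
$$|\nabla_k\mathcal F|\ \ge\ \frac{r_k}{r_j}\,|\mathcal F|,$$
*and the inequality is strict if $k\ge2$. In particular,*
$$\frac{f_0}{r_0}\le\frac{f_1}{r_1}<\frac{f_2}{r_2}<\dots<\frac{f_b}{r_b}.$$

The polytope need not be simple, simplicial or rational. Hinman's inequalities (2) are the case $j=0$ and its polar.

**Corollary 2.** *Björner's conjecture is true. Moreover, for $0\le j<\lceil (d-1)/4\rceil$ there is an injection sending each $j$-face to a $(j+1)$-face that contains it.*

**Corollary 3.** *For $0\le j<k\le d-1$, the infimum of $f_k(P)/f_j(P)$ over all $d$-polytopes equals $r_k/r_j$ if $k\le\lceil d/2\rceil$, and equals $0$ otherwise.*

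By polarity this also determines the infimum when $j>k$. So it determines all inequalities $f_k\ge Cf_j$ that are valid for $d$-polytopes.

**Corollary 4.** *The $f$-vector of every 6-polytope is unimodal.*

Unimodality was known for $d\le5$, and it fails for $d=8$ (see [14, 16]). We do not settle $d=7$.

### The method

We share our main tools with Braden's work on Koszul duality for toric varieties [5, §§4.3–4.4]. The hard Lefschetz theorem restricts the degrees of the generators of the minimal extension sheaf of a fan, which is a sheaf of modules over polynomial functions. Braden transfers these restrictions to finite complexes indexed by the cones, and then interprets them on the dual cone.

We transfer hard Lefschetz to the cellular chain complex of the normal fan of $P$. Where Braden uses a Koszul functor, we use a residue pairing built from Brion's integration formula [8]. Braden's duality theorem itself is not needed.

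To a set $X$ of cones of dimension $c$ we attach a finite-dimensional graded module $N$. Its degree $c$ part is dual to the space of cycles supported on $X$. Its total dimension is at most $|X|$, however complicated the individual cones are. Hard Lefschetz then shows that only a limited fraction of $N$ lies in degree $c$. For simplicial polytopes, the use of hard Lefschetz to study subcomplexes goes back to Kalai [12].

## 2. Reduction to an inequality for cycles

Let $\Sigma$ be the normal fan of $P$. It is a complete fan of pointed cones in a $d$-dimensional real vector space $V$. The $j$-faces of $P$ correspond to the $(d-j)$-dimensional cones of $\Sigma$, with inclusions reversed. We write $o$ for the zero cone.

Let $C_c$ be the real vector space spanned by the oriented $c$-dimensional cones, where reversing an orientation changes the sign. Let $\partial:C_c\to C_{c-1}$ be the usual boundary map. Up to a shift, this is the augmented cellular chain complex of the decomposition that $\Sigma$ induces on a sphere. For a set $X$ of $c$-dimensional cones, put
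$$Z(X)=\{z\in C_c:\ \partial z=0,\ z\text{ is supported on }X\}.$$

For $j\ge1$ put
$$s_j=\binom{a-1}{j-1}+\binom{b-1}{j-1}.$$
Then $r_j=s_j+s_{j+1}$, and $s_j>0$ for $1\le j\le b$.

**Theorem 5.** *Let $1\le j\le b$, and let $X$ be a nonempty set of cones of $\Sigma$ of dimension $c=d-j$. Then*
$$|X|>\frac{r_j}{s_j}\,\dim Z(X).$$

We prove this in §§3–6. First we deduce the results of the introduction.

**Proof of Theorem 1.** Since $\nabla_k\mathcal F=\nabla_k\nabla_{k-1}\mathcal F$ for $k\ge j+2$, it suffices to treat $k=j+1$.

If $j=0$, each vertex lies on at least $d$ edges and each edge has two vertices. This gives the factor $d/2=r_1/r_0$.

Let $1\le j<b$. Let $X$ and $X'$ be the sets of normal cones of the members of $\mathcal F$ and of $\nabla_{j+1}\mathcal F$. Then $X'$ is the set of facets of members of $X$. The map $\partial$ sends the span of $X$ into $Z(X')$, with kernel $Z(X)$. Theorem 5 for $X$ therefore gives
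$$\dim Z(X')\ge|X|-\dim Z(X)>\Big(1-\frac{s_j}{r_j}\Big)|X|=\frac{s_{j+1}}{r_j}|X| .$$
Theorem 5 for $X'$ now gives
$$|X'|>\frac{r_{j+1}}{s_{j+1}}\dim Z(X')>\frac{r_{j+1}}{r_j}|X|.\qquad\square$$

**Proof of Corollary 2.** If $j<\lceil(d-1)/4\rceil$, then $d\ge4j+2$, so $b\ge a\ge2j+1$. Hence $j+1\le b$ and $r_{j+1}\ge r_j$.

For $j\ge1$, the strict inequality in Theorem 1 gives $f_{j+1}>f_j$. For $j=0$ and $d\ge3$, we have $f_1\ge\frac d2f_0>f_0$. This proves the first half of (1).

The second half is the first half applied to the polar polytope, because
$$d-1-\lceil(d-1)/4\rceil=\lfloor3(d-1)/4\rfloor.$$

Finally, $|\nabla_{j+1}\mathcal F|\ge|\mathcal F|$ for every set $\mathcal F$ of $j$-faces. Hall's marriage theorem gives the injection. $\square$

**Proof of Corollary 3.** The lower bound is Theorem 1. For the upper bound we use duals of neighborly polytopes, as Hinman did for $j=0$ in [10].

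Let $P_n$ be the polar of the cyclic $d$-polytope with $n$ vertices. By [15, Ch. 8],
$$f_j(P_n)=\sum_{i=0}^d\binom ij h_i,\qquad h_i=h_{d-i}=\binom{n-d-1+i}{i}\quad(0\le i\le a).$$
Let $n\to\infty$. For $j\le b$ we get $f_j(P_n)\sim\gamma\, r_jn^a$, where $\gamma>0$ depends only on $d$. For $j>b$, the number $f_j(P_n)$ has order $n^{d-j}$, and $d-j<a$. Both cases of the corollary follow. $\square$

**Proof of Corollary 4.** For $d=6$, (1) reads $f_0<f_1<f_2$ and $f_3>f_4>f_5$. Such a sequence is unimodal, whichever of $f_2,f_3$ is larger. $\square$

## 3. Two cited theorems

Give $\Sigma$ the topology whose open sets are its subfans. For a sheaf $\mathcal G$ and a cone $\tau$, write $\mathcal G(\tau)$ for the sections on the fan of all faces of $\tau$. Write $\mathcal G(\partial\tau)$ for the sections on the fan of its proper faces.

Let $\mathcal A$ be the sheaf of conewise polynomial functions, graded so that linear functions have degree $1$. Thus $\mathcal A(\tau)$ is the ring of polynomials on $\operatorname{span}\tau$. Let $A\subset\mathcal A(\Sigma)$ be the ring of polynomials on $V$, and let $A_+$ be its positive-degree part. The support function $\ell\in\mathcal A(\Sigma)_1$ of $P$ is strictly convex with respect to $\Sigma$.

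**Theorem A** (Barthel–Brasselet–Fieseler–Kaup [2], Bressler–Lunts [7], Karu [13]; see also [6, §2]). *There is a sheaf $\mathcal L$ of nonnegatively graded $\mathcal A$-modules on $\Sigma$, the minimal extension sheaf, with the following properties.*

1. *$\mathcal L(o)=\mathbb R$ in degree $0$, and each $\mathcal L(\tau)$ is a finitely generated free $\mathcal A(\tau)$-module.*
2. *$\mathcal L$ is flabby: every section on a subfan extends to $\Sigma$.*
3. *(Hard Lefschetz.) Put $L=\mathcal L(\Sigma)$ and $\overline L=L/A_+L$. Then $\overline L$ lies in degrees $0,\dots,d$, and $\ell^{d-2i}:\overline L_i\to\overline L_{d-i}$ is bijective for $0\le i\le a$.*

Let a variable $t$ act on $\overline L$ as $\ell$. By the Lefschetz decomposition, part 3 implies:

$(*)$ As an $\mathbb R[t]$-module, $\overline L$ has finitely many homogeneous generators $m_\nu$, of degrees $i_\nu\in\{0,\dots,a\}$, such that $t^{d-2i_\nu+1}m_\nu=0$.

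We also use the normalized matching property of a product of chains.

**Theorem B** (Anderson [1]). *Let $T$ be the set of divisors of a monomial, and let $O\subset T$ be closed under taking divisors. Let $T_k$ and $O_k$ be their subsets of degree $k$. Then $|O_k|/|T_k|$ is nonincreasing in $k$, over the range where $T_k\ne\emptyset$.*

## 4. Integration over cones

Fix a barycentric subdivision $\Sigma'$ of $\Sigma$. For a subfan $\Delta\subset\Sigma$, let $\mathcal B(\Delta)$ be the graded ring of functions on the support of $\Delta$ that are polynomial on each cone of $\Sigma'$ in that support. This defines a sheaf of $\mathcal A$-modules on $\Sigma$.

The sheaf $\mathcal B$ is flabby. Indeed, $\mathcal B(\Delta)$ is the Stanley–Reisner ring of the subdivided subfan, and restriction is the usual surjection of Stanley–Reisner rings.

There is a degree-preserving morphism of $\mathcal A$-modules
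$$\varphi:\mathcal L\to\mathcal B$$
that is the identity at $o$. To construct it, suppose it is defined on the proper faces of $\tau$. Since $\mathcal L(\tau)$ is free, the composite $\mathcal L(\tau)\to\mathcal L(\partial\tau)\to\mathcal B(\partial\tau)$ lifts through the surjection $\mathcal B(\tau)\to\mathcal B(\partial\tau)$. We fix one such $\varphi$.

### The integral

Let $W$ be a $c$-dimensional real vector space with a Lebesgue measure, and let $\sigma\subset W$ be a full-dimensional simplicial cone. Choose generators of $\sigma$ that span a parallelepiped of volume $1$, and let $x_1,\dots,x_c$ be the dual coordinates. The polynomial
$$\chi_\sigma=x_1\cdots x_c$$
does not depend on this choice.

Let $H=\ker\lambda$ be a hyperplane in $W$. Give it the measure defined by
$$\operatorname{vol}_H(v_1,\dots,v_{c-1})=\operatorname{vol}_W(v_1,\dots,v_{c-1},v),\qquad \lambda(v)=1.$$
The rational function $\lambda/\chi_\sigma$ has no pole along $H$, and
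$$\frac{\lambda}{\chi_\sigma}\bigg|_H=\begin{cases}\varepsilon_\sigma/\chi_\delta&\text{if $\sigma$ has a facet }\delta\subset H,\\ 0&\text{otherwise.}\end{cases}\tag{3}$$
Here $\varepsilon_\sigma=\pm1$ is the sign of $\lambda$ on the interior of $\sigma$. In the first case, we may choose the generators so that the first $c-1$ generate $\delta$ and $x_c=\varepsilon_\sigma\lambda$, which gives the formula. In the second case, $\lambda$ does not divide $\chi_\sigma$.

Now let $\tau\in\Sigma$ have dimension $c$, and choose a Lebesgue measure on its span. Following Brion [8], for $g\in\mathcal B(\tau)$ put
$$I_\tau(g)=\sum_\sigma\frac{g_\sigma}{\chi_\sigma}.$$
The sum is over the $c$-dimensional cones $\sigma\in\Sigma'$ contained in $\tau$, and $g_\sigma$ is the polynomial that equals $g$ on $\sigma$. For the zero cone we set $I_o(g)=g$.

Thus $I_\tau(g)$ is a rational function on $\operatorname{span}\tau$. The map $I_\tau$ is $\mathcal A(\tau)$-linear and lowers degrees by $c$. Changing the measure multiplies it by a positive constant.

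**Lemma 6.** *Let $c\ge1$, and let $\tau\in\Sigma$ have dimension $c$.*

*(a) Let $\rho$ be a facet of $\tau$, and let $\lambda$ be a linear form on $\operatorname{span}\tau$ that vanishes on $\rho$ and is positive on $\tau\setminus\rho$. For $g\in\mathcal B(\tau)$, the restriction of $\lambda I_\tau(g)$ to $\operatorname{span}\rho$ is a positive multiple of $I_\rho(g|_\rho)$.*

*(b) If $g\in\mathcal B(\tau)$ vanishes on $\partial\tau$, then $I_\tau(g)$ is a polynomial.*

*(c) Let $\pi:V\to W=\mathbb R^c$ be a linear map that is bijective on the span of every $c$-dimensional cone of $\Sigma$. Use $\pi$ to identify each such span with $W$, including its orientation and measure. If $z=\sum_\tau z_\tau\tau\in C_c$ is a cycle and $g\in\mathcal B(\Sigma)$, then $\sum_\tau z_\tau I_\tau(g|_\tau)$ is a polynomial on $W$.*

**Proof.** (a) We have $\tau\cap\operatorname{span}\rho=\rho$. Each $(c-1)$-dimensional cone of $\Sigma'$ in $\rho$ is a facet of exactly one $c$-dimensional cone of $\Sigma'$ in $\tau$. Now apply (3).

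We treat (b) and (c) together. In (b), take $W=\operatorname{span}\tau$, let $\pi$ be the identity of $W$, and take $z=\tau$. In both cases, let $z'=\sum z_\sigma\sigma$ be the subdivision of the chain $z$, with each $\sigma$ oriented by $W$. The function in question is
$$R=\sum_\sigma z_\sigma\,\frac{g_\sigma}{\chi_{\pi\sigma}} .$$

Each denominator is a product of pairwise nonproportional linear forms. So $R$ is a polynomial provided that $(\lambda R)|_H=0$ for every hyperplane $H=\ker\lambda$ in $W$. By (3),
$$(\lambda R)|_H=\sum_\delta\Big(\sum_{\sigma\supset\delta}\varepsilon_{\pi\sigma}z_\sigma\Big)\frac{g_\delta}{\chi_{\pi\delta}},$$
where $\delta$ runs over the facets of the cones $\sigma$ that satisfy $\pi\delta\subset H$.

Up to sign, the inner sum is the coefficient of $\delta$ in $\partial z'$. In (c), subdivision commutes with $\partial$, so $\partial z'=0$. In (b), the chain $\partial z'$ is supported on the boundary of $\tau$, where $g_\delta=0$. In both cases $(\lambda R)|_H=0$. $\square$

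The next lemma shows that $\mathcal L$ has enough sections to detect every cone.

**Lemma 7.** *Let $\tau\in\Sigma$ have dimension $c\ge0$. Then $I_\tau(1)\ne0$. Moreover, there is a section $e_\tau\in L_c$ such that*

- *$e_\tau$ vanishes on every cone of dimension at most $c$ other than $\tau$, and*
- *$I_\tau(\varphi(e_\tau)|_\tau)$ is a nonzero constant.*

**Proof.** The first statement follows from Lemma 6(a) by induction on $c$.

We construct $e_\tau$ by induction too. For $c=0$, extend $1\in\mathcal L(o)$ to a global section $e_o$ of degree $0$.

For $c\ge1$, choose $\rho$ and $\lambda$ as in Lemma 6(a), and put
$$e=\lambda\cdot(e_\rho|_\tau)\in\mathcal L(\tau)_c .$$
This section vanishes on $\rho$ because $\lambda$ does. It vanishes on the other proper faces of $\tau$ because $e_\rho$ does. By Lemma 6(b), $I_\tau(\varphi(e))$ is a polynomial. It is homogeneous of degree $0$, so it is constant. By Lemma 6(a), this constant is a positive multiple of $I_\rho(\varphi(e_\rho)|_\rho)$, which is nonzero.

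Since $e$ vanishes on $\partial\tau$, it extends by zero to the subfan of all cones of dimension at most $c$. By flabbiness it extends further to a section $e_\tau\in L_c$. $\square$

Note that $\varphi(e_o)$ is constant on each cone of $\Sigma'$ and equals $1$ at the origin. Hence $\varphi(e_o)=1$.

## 5. A module attached to a set of cones

Fix $j$, $c=d-j$ and $X$ as in Theorem 5. Then $c\ge a\ge1$.

Choose $\pi:V\to W=\mathbb R^c$ as in Lemma 6(c); a generic linear map will do. Let $S$ be the ring of polynomials on $W$, regarded as a subring of $A$ through $\pi$. Let $S_+$ be its positive-degree part and $Q$ its field of fractions.

For $\tau\in X$ and $g\in L$, put
$$J_\tau(g)=I_\tau(\varphi(g)|_\tau)\in Q.$$
A function $p\in\mathcal A(\Sigma)$ is given by a single polynomial on $\tau$. Under the identification of $\operatorname{span}\tau$ with $W$, this polynomial is an element $p_\tau\in S$, and
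$$J_\tau(pg)=p_\tau J_\tau(g).\tag{4}$$
If $p\in S$, then $p_\tau=p$.

For $z\in Z(X)$ define
$$\Phi_z(g)=\sum_{\tau\in X}z_\tau J_\tau(g).$$
By Lemma 6(c), $\Phi_z$ is an $S$-linear map $L\to S$ of degree $-c$. In particular, $\Phi_z(g)$ can be evaluated at $0\in W$. The value depends only on the degree $c$ component of $g$.

Define
$$K=\{g\in L:\ \Phi_z(pg)(0)=0\text{ for all }z\in Z(X),\ p\in\mathcal A(\Sigma)\},\qquad N=L/K.$$
It suffices to test homogeneous $p$, so $K$ is a graded $\mathcal A(\Sigma)$-submodule. It contains $S_+L$, and it contains $L_i$ for all $i>c$. Thus $N$ is a finite-dimensional graded module in degrees $0,\dots,c$, and $S_+N=0$.

**Proposition 8.**

*(a) $\dim N_c=\dim Z(X)$.*

*(b) $\dim N\le|X|$.*

*(c) If $\dim N=|X|$, then $N_0\ne0$.*

**Proof.** (a) The space $K_c$ is the common kernel of the functionals $\Phi_z:L_c\to\mathbb R$. So it suffices to show that the linear map $z\mapsto\Phi_z|_{L_c}$ is injective. This holds because, by Lemma 7, $\Phi_z(e_\tau)$ is $z_\tau$ times a nonzero constant for each $\tau\in X$.

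(b) Put $n=\dim N$. By the definition of $K$, the functionals $g\mapsto\Phi_z(pg)(0)$ with $p$ homogeneous span $N^*$. Choose a basis among them, given by pairs $(z^\alpha,p^\alpha)$ for $1\le\alpha\le n$. These functionals are nonzero, so $\deg p^\alpha\le c$.

Choose $g^1,\dots,g^n\in L$ representing the dual basis of $N$. The $n\times n$ matrix
$$M_{\alpha\beta}=\Phi_{z^\alpha}(p^\alpha g^\beta)$$
has polynomial entries, and its value at $0$ is the identity matrix. Hence it has rank $n$ over $Q$.

On the other hand, (4) gives
$$M_{\alpha\beta}=\sum_{\tau\in X}U_{\alpha\tau}\,J_\tau(g^\beta),\qquad U_{\alpha\tau}=z^\alpha_\tau\,p^\alpha_\tau .$$
So $M$ factors through the vector space $Q^X$, and $n\le|X|$.

(c) If $n=|X|$, the square matrix $U$ is invertible over $Q$. By Lemma 7, the vector with entries $J_\tau(e_o)=I_\tau(1)$ is nonzero. Hence for some $\alpha$,
$$\Phi_{z^\alpha}(p^\alpha e_o)=\sum_{\tau\in X} U_{\alpha\tau}J_\tau(e_o)\ne0 .$$
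This is a homogeneous polynomial of degree $\deg p^\alpha-c\le0$, so it is a nonzero constant. Therefore $e_o\notin K$, and $N_0\neq 0$. $\square$

## 6. The Lefschetz estimate

Put $\kappa=r_j/s_j$. We first count monomials.

**Lemma 9.** *Let $0\le i\le a$. Let $O$ be a set of monomials $t^uy_1^{\alpha_1}\cdots y_j^{\alpha_j}$ with $u\le d-2i$, closed under taking divisors. Then*
$$\sum_{k=0}^{c-i}|O_k|\ \ge\ \kappa\,|O_{c-i}|.$$
*The inequality is strict if $i=0$ and $O\ne\emptyset$.*

**Proof.** Let $T$ be the set of divisors of $t^{d-2i}(y_1\cdots y_j)^c$. It contains every member of $O$ of degree at most $c-i$. Theorem B, applied to $O\cap T$, gives
$$\sum_{k=0}^{c-i}|O_k|\ge\kappa_i|O_{c-i}|,\qquad\text{where}\quad \kappa_i=\frac{\sum_{k=0}^{c-i}|T_k|}{|T_{c-i}|}.$$
We will show that $\kappa_i\ge\kappa$ and $\kappa_0>\kappa$. This proves the inequality. It also proves strictness when $i=0$ and $O_c\ne\emptyset$. If $i=0$, $O\neq\emptyset$ and $O_c=\emptyset$, strictness follows from $1\in O$.

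Fix the exponent $u$ of $t$ and put $q=d-i-u$, so that $i\le q\le d-i$. A monomial with this exponent has degree $c-i$ exactly when its degree in the variables $y$ is $q-j$. The number of monomials of degree $q-j$ in $j$ variables is
$$w(q)=\begin{cases}\binom{q-1}{j-1}&q\ge j,\\0&q<j.\end{cases}$$
The number of degree at most $q-j$ is $\binom qj=q\,w(q)/j$. Therefore
$$j\kappa_i=\frac{\sum_{q=i}^{d-i}q\,w(q)}{\sum_{q=i}^{d-i}w(q)}.\tag{5}$$
In particular, $\kappa_a=r_j/s_j=\kappa$ for both parities of $d$.

Group the terms of (5) into the sets $\{q,d-q\}$ with $b\le q\le d-i$. The function $w$ is nondecreasing, and $w(q)>0$ for $q\ge b$ because $b\ge j$. The $w$-weighted mean of the set $\{q,d-q\}$ is
$$\mu(q)=\frac d2+\Big(q-\frac d2\Big)\frac{1-\theta(q)}{1+\theta(q)},\qquad\theta(q)=\frac{w(d-q)}{w(q)}\in[0,1].$$
Since $\theta$ is nonincreasing, $\mu$ is nondecreasing on $b\le q\le d$.

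By (5), $j\kappa_i$ is an average of $\mu(b),\dots,\mu(d-i)$ with positive weights. Also $\mu(b)=j\kappa$. Hence $\kappa_i\ge\kappa$. Finally, $w(0)=0$ gives $\mu(d)=d>b\ge\mu(b)$, so $\kappa_0>\kappa$. $\square$

**Proposition 10.** *We have $\dim N\ge\kappa\dim N_c$. The inequality is strict if $N_0\ne0$.*

**Proof.** The ring $B=A/S_+A$ is a polynomial ring $\mathbb R[y_1,\dots,y_j]$ in $d-c=j$ variables. Since $S_+N=0$, the space $N$ is a graded $B[t]$-module, with $t$ acting as $\ell$.

Let $\mathfrak m=(y_1,\dots,y_j)$, and form the associated graded module
$$G=\bigoplus_{k\ge0}\mathfrak m^kN/\mathfrak m^{k+1}N .$$
Give $G$ the grading inherited from $N$, so that $\dim G_i=\dim N_i$ for all $i$. It is a graded $B[t]$-module: each variable $y$ maps the $k$-th summand to the next one, and $t$ preserves each summand.

The module $G$ is generated over $B$ by its summand $N/\mathfrak mN$. As an $\mathbb R[t]$-module, that summand is a quotient of $\overline L$. By $(*)$, the $B[t]$-module $G$ therefore has homogeneous generators $m_1,m_2,\dots$, finite in number, such that
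$$i_\nu=\deg m_\nu\in\{0,\dots,a\},\qquad t^{d-2i_\nu+1}m_\nu=0 .$$

Filter $G$ by the submodules generated by $m_1,\dots,m_\nu$. The $\nu$-th subquotient is a cyclic module $B[t]/\mathfrak a_\nu$ with its generator in degree $i_\nu$. Here $\mathfrak a_\nu$ is a homogeneous ideal containing $t^{d-2i_\nu+1}$.

Fix a monomial order. The monomials outside the initial ideal of $\mathfrak a_\nu$ form a basis $O^\nu$ of this subquotient. The set $O^\nu$ satisfies the hypotheses of Lemma 9 with $i=i_\nu$. Since $N$ lies in degrees at most $c$, summing over $\nu$ gives
$$\dim N=\sum_\nu\sum_{k=0}^{c-i_\nu}|O^\nu_k|\ \ge\ \kappa\sum_\nu|O^\nu_{c-i_\nu}|=\kappa\dim N_c .$$

If $N_0\ne0$, then some $\nu$ has $i_\nu=0$ and $O^\nu\ne\emptyset$. Lemma 9 is strict for that $\nu$, so the sum is strict. $\square$

**Proof of Theorem 5.** Propositions 8 and 10 give
$$|X|\ \ge\ \dim N\ \ge\ \kappa\dim N_c=\frac{r_j}{s_j}\dim Z(X).$$
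If the first inequality is an equality, then $N_0\ne0$ by Proposition 8(c), and so the second inequality is strict. $\square$

This completes the proofs of Theorem 1 and Corollaries 2–4.
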